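# The operator product expansion converges in P(φ)₂ at every coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, without perturbation theory, that Wilson's operator product expansion converges in the two-dimensional Euclidean P(φ)₂ models, for every interaction polynomial and every coupling strength. The local operators at one point form a dense subspace of the Hilbert space of any circle around it. After a finite triangular renormalisation, the expansion converges absolutely whenever that circle separates the expanded fields from the others. Its coefficients are state independent, obey Wilson's scaling bounds and are associative. We also prove an abstract version for form-bounded relevant deformations of conformal field theories.

## 1. The problem and previous results

Wilson's operator product expansion (OPE) [1] reads

$$\langle O_1(x_1)\cdots O_s(x_s)\,\cdots\rangle\sim\sum_B C^B(x_1,\dots,x_s)\,\langle O_B(0)\,\cdots\rangle .$$

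Does it converge at finite distances in an interacting theory without conformal symmetry? The best previous results I know are the following.

* **Perturbation theory.** The expansion is asymptotic at each order (Zimmermann [2], Keller–Kopper [3], and Fröb–Holland [4] for Yang–Mills theory). In φ⁴₄ it converges at each *fixed loop order* (Hollands–Kopper [5], Holland–Hollands–Kopper [6]) and is associative (Holland–Hollands [7]). These results do not sum over loop orders.
* **Conformal theories.** The expansion converges because of the state–operator correspondence (Mack [8], Pappadopulo–Rychkov–Espin–Rattazzi [9]).
* **Non-conformal theories beyond perturbation theory.** Short-distance asymptotics were obtained by Iagolnitzer–Magnen [10] and, under a phase-space hypothesis, by Bostelmann [11]. For sine-Gordon, Karrila–Virtanen–Webb [12] found the singular terms for derivative fields, and Gubinelli–Paulovics [13] constructed composite fields.

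In November 2026, Albert, Forslund and Homrich [14, footnote 3] wrote: "In a theory with a mass scale, the state-operator correspondence is missing and, with it, any general statement about the convergence of the OPE."

Theorem 1 proves both the correspondence and convergence for all P(φ)₂ models. To my knowledge it is the first non-perturbative convergence theorem for the OPE of an interacting, non-conformal field theory in flat space.

**Method.** I use the key idea of [4], which builds on [3, 5]. Composite operators and the OPE remainder solve one linear flow equation. Triangular subtraction at a finite scale makes the remainder "oversubtracted". It is then bounded by induction along a hierarchy, with relevant and irrelevant terms integrated from opposite ends of the flow.

Here the flow parameter is the radius of a circle, and the argument is applied to the adjoint flow. Induction on loop order becomes a *finite* induction on polynomial degree, started from a non-perturbative bound. This controls very short distances. Logarithmic convexity, in the manner of Agmon–Nirenberg [15], then carries the estimate to finite distances. The circle Hilbert space is the one used for Liouville theory in [16].

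## 2. Setting and main theorem

### The radial flow

Let $P$ be a real polynomial of even degree $n\ge4$ with leading coefficient $a>0$. Let $M$ be the σ-finite law of the planar free field with covariance $-\log|x-y|$, with its additive constant distributed by Lebesgue measure. It is invariant under translations and dilations. Given the field outside a disc, the field inside is its harmonic extension plus an independent Dirichlet field.

Wick powers are limits of Hermite polynomials of variance $\log(1/\varepsilon)$ in the ε-circle average. Put $S(A)=\int_A{:}P(\varphi){:}$.

On the circle of radius $e^t$, write

$$\varphi=c+\zeta(\theta),\qquad \zeta(\theta)=\sum_{l\ge1}l^{-1/2}(\xi_l\cos l\theta+\xi_{-l}\sin l\theta),$$

and let $\Phi_t=(c_t,\xi_t)$ be these coordinates. Their law is $dc\,d\gamma(\xi)$, with γ standard Gaussian. As $t$ decreases, $\Phi_t$ is a Markov process with generator $-H_0$, where

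$$H_0=-\tfrac12\partial_c^2+N,\qquad N=\sum_{l\neq0}|l|\,(-\partial_{\xi_l}^2+\xi_l\partial_{\xi_l}),\qquad\text{on }\mathcal H=L^2(dc\,d\gamma).$$

The eigenvalues $0,1,2,\dots$ of $N$ are called *levels*. The interaction in the annulus $e^s<|x|<e^t$ equals $\int_s^tV(u,\Phi_u)\,du$, where

$$V(t)=e^{2t}W(t),\qquad W(t)=\int_0^{2\pi}{:}P_t(c+\zeta(\theta)){:}\,d\theta,\qquad P_t=e^{t\partial^2/2}P .$$

In this formula Wick ordering refers to γ. The radial flow is

$$U(t,s)f=E\big[f(\Phi_s)\,e^{-\int_s^tV}\,\big|\,\Phi_t\big],\qquad s\le t .$$

### Local operators

Let $\mathcal C_k$ be the space of Gaussian polynomials of total degree at most $k$ in $(c,\xi)$, completed in Gaussian $L^2$. Then $W$ is a polynomial in $t$ with values in $\mathcal C_n$.

A *monomial* $p$ is a power of $c$ times a finite product of Hermite polynomials in the $\xi_l$. Monomials of level ℓ and degree $k$ label the products of $k$ fields from $\varphi,\partial^l\varphi,\bar\partial^l\varphi$ with ℓ derivatives in total. As usual, mixed derivatives are omitted because of the field equation. Define the *dimension*

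$$[p]=\ell+k/n .$$

Giving φ the small positive dimension $1/n$ leaves finitely many monomials below any dimension.

Define counterterms $g_i\in\mathcal C_{k+ni}[t]$ by

$$g_0=e^{t\partial_c^2/2}p,\qquad \big(\partial_t-\tfrac12\partial_c^2+N+2i-\ell\big)g_i=-Wg_{i-1}. \tag{1}$$

These equations can be solved with coefficients in the domain of $N$. Indeed, $\partial_t-\frac12\partial_c^2$ is locally nilpotent and commutes with $N$. Off the kernel of $N+2i-\ell$, use the terminating Neumann series. On the kernel, apply $\int_0^te^{(t-u)\partial_c^2/2}(\cdot)\,du$.

For $2I\ge\ell$, put

$$F_p(t)=\sum_{i=0}^Ie^{(2i-\ell)t}g_i(t),\quad\text{so that}\quad(\partial_t+H_0+V)F_p=e^{(2I+2-\ell)t}Wg_I. \tag{2}$$

To insert the local operator $O_p$ at $x$, remove the interaction from the disc of radius $e^u$ around $x$, insert $F_p(u)$ on its boundary, and let $u\to-\infty$. Extend $p\mapsto O_p$ linearly. For $p=c^k$ this gives the usual ${:}\varphi^k{:}$. Approximate solutions of a flow equation are used similarly in [13].

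Let $X=O_1(x_1)\cdots O_s(x_s)$, with distinct points in the open disc $D_{e^t}$. Let $\Psi_X(t)$ be the conditional expectation, given $\Phi_t$, of these insertions times the interaction weight in that disc. Section 3 shows that the limit exists and lies in $\mathcal H$. For a single operator at the origin, write $\psi_p(t)$.

A *state* on $D_R$ is a vector $\chi\in\mathcal H$, which encodes everything outside the disc. We set

$$\langle X\rangle_\chi=\langle\chi,\Psi_X(\log R)\rangle .$$

**Theorem 1.** Fix any $P$ as above and any $R>0$.

**(a) State–operator correspondence.** The map $p\mapsto\psi_p(\log R)$ is injective and has dense range in $\mathcal H$.

Apply Gram–Schmidt in order of increasing dimension. This mixes each operator with finitely many operators of equal or lower dimension. Call the resulting operators $O_B$, their dimensions $[B]$ and their vectors $\psi_B$. Define the state-independent coefficients $C_X^B=\langle\psi_B,\Psi_X(\log R)\rangle$.

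**(b) Convergence.** If all $|x_i|<r<R$, then in every state χ

$$\langle X\rangle_\chi=\sum_BC^B_X\,\langle O_B(0)\rangle_\chi .$$

There are $C,\kappa>0$, depending only on $P$ and $R$, such that for $\Delta\in\frac1n\mathbb N$ with $\Delta\ge\max(2,R/r)$,

$$\sum_{[B]\ge\Delta}\big|C_X^B\,\langle O_B(0)\rangle_\chi\big|\le C\,\|\chi\|\,\|\Psi_X(\log r)\|\,\Big(\frac rR\Big)^{\kappa\Delta/\log\Delta}. \tag{3}$$

**(c) Wilson scaling.** Replace $x_i$ by $\lambda x_i$ and put $d=\sum_i[O_i]$. For each fixed $\Delta\in\frac1n\mathbb N$ and $\varepsilon>0$, the left side of (3) is $O(\lambda^{\Delta-d-\varepsilon})$ as $\lambda\to0$. Also $C^B_X=O(\lambda^{[B]-d-\varepsilon})$.

**(d) Associativity.** Let $D'$ be a disc with centre $z$ and closure in $D_R$. Suppose the points of $X$ lie in $D'$ and those of another product $X'$ lie in $D_R\setminus\overline{D'}$. Let $O'_A$ and $C'^A$ be the basis and coefficients belonging to $D'$. Then, with absolute convergence,

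$$C^B_{XX'}=\sum_AC'^A_X\,C^B_{O'_A(z)X'} .$$

**(e) Infinite volume.** Let ν be an infinite-volume limit point of the periodic P(φ)₂ measures (see Section 6). Let $X'$ be a product of local operators at points outside $\overline{D_R}$. Then $X\mapsto\langle XX'\rangle_\nu$ is a state on $D_R$, so (b) and (c) apply to it. Moreover, among these measures, ν is determined by its one-point functions $\langle O_p(0)\rangle_\nu$.

The radius $R$ is Wilson's factorisation scale, and it may be arbitrarily large. Convergence of an OPE always refers to a choice of operator basis. I do not claim convergence in every basis, or that the logarithm in (3) is necessary.

A dilation shifts $t$ and replaces $P$ by $R^2P_{\log R}$. It preserves the form of (1) and the degree bounds, which are all that we use about the counterterms. **We therefore take $R=1$.**

## 3. Estimates on the flow

On the closed unit disc, let $\mathbb P$ be obtained from $M$ by making $c_0$ standard Gaussian. It is the Gaussian measure with covariance $1-\log|x-y|$. Under $\mathbb P$, the field on any circle of radius $e^t$ in the disc has law $\mathcal N(0,1+|t|)\otimes\gamma$. Write $\|f\|_{q,t}$ for the corresponding $L^q$ norm.

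We use three standard facts [17, 18].

* **Hypercontractivity.** A Gaussian polynomial of degree at most $k$ satisfies $\|f\|_q\le(q-1)^{k/2}\|f\|_2$ for $q\ge2$.
* **Gross's inequality.** For real $G(\xi)$, we have $G\le N+\frac12\log E_\gamma e^{2G}$ as quadratic forms.
* **Nelson's estimate.** $\sup_{A\subset D_1}E_{\mathbb P}\,e^{-qS(A)}<\infty$ for every $q>0$.

The first lemma is a pathwise form of Nelson's argument.

**Lemma 1.** There is a function $Y(\xi)\ge1$ with all exponential moments such that, for $t\le0$,

$$V(t)\ge ae^{2t}c^n-e^tY,\qquad -e^tY\le V'(t)\le3V(t)+e^tY .$$

*Proof.* Let $\zeta_i$ be the part of ζ with $l\le2^i$. Its variance is at most $1+i$. Put

$$R_{j,i}=\int({:}\zeta^j{:}-{:}\zeta_i^j{:})\,d\theta,\qquad 1\le j\le n .$$

The covariances of ζ and $\zeta_i$ are bounded in every $L^q(d\theta)$ and differ by $O(2^{-i/2})$ in $L^2(d\theta)$. Hence $\|R_{j,i}\|_2\le C2^{-i/4}$.

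Let $i_*\ge1$ be the first $i$ for which all $|R_{j,i}|\le1$. Hypercontractivity and Chebyshev's inequality give

$$\gamma(i_*>i)\le C\exp(-2^{i/2n}/C).$$

So $i_*^{n/2}$ has all exponential moments.

Let $Q$ have degree $n$, leading coefficient $a$ or $2a$, and other coefficients bounded by $K\ge1$. Young's inequality gives ${:}Q(c+\zeta_i){:}\ge\frac a2(c+\zeta_i)^n-CK^ni^{n/2}$. Jensen's inequality gives $\int(c+\zeta_i)^nd\theta\ge2\pi c^n$. Therefore

$$\int{:}Q(c+\zeta){:}=\int{:}Q(c+\zeta_{i_*}){:}+\sum_{j\ge1}\frac{Q^{(j)}(c)}{j!}R_{j,i_*}\ge ac^n-CK^ni_*^{n/2}.$$

Apply this to $P_t$, $2P_t+\frac12P_t''$ and $P_t-\frac12P_t''$, which give $V$, $V'$ and $3V-V'$. In each case $K$ grows polynomially in $|t|$, so $e^{2t}K^n\le Ce^t$. Take $Y=Ci_*^{n/2}$. ∎

By Gross's inequality there is $b>0$ with

$$Y\le\tfrac12H_0+b. \tag{4}$$

**Lemma 2.** For $s<t\le0$, the operator $U(t,s)$ is injective on $\mathcal H$, has norm at most $e^b$, and tends weakly to $1$ as the interval shrinks to a point.

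Let $\chi(t)=U(0,t)^*\chi$. There is $\theta\in[t/(es),1]$ such that

$$\|\chi(t)\|\le e^{2b}\,\|\chi\|^{1-\theta}\,\|\chi(s)\|^\theta. \tag{5}$$

If $\Lambda\ge4b$ and $E_\Lambda=\mathbf 1(H_0<\Lambda)$, then

$$\|\chi(s)\|^2\le e^{-\Lambda(t-s)/2}\|\chi(t)\|^2+2\sup_{s\le u\le t}\|E_\Lambda\chi(u)\|^2. \tag{6}$$

*Proof.* **Truncation.** Let $V_J$ equal $V$ on the set where all coefficients of the polynomial $t\mapsto W(t)$ are at most $J$ in absolute value, and zero elsewhere. Then $V_J$ is bounded and smooth in $t$, and

$$V_J\ge-e^tY,\qquad -e^tY\le V_J'\le3V_J+Y .$$

Put $H=H_0+V_J$. By (4),

$$H\ge\tfrac12H_0-e^tb,\qquad Y\le H+2b .$$

By the Feynman–Kac formula for bounded potentials, the corresponding $U_J$ is the classical propagator of $H$. Its norm is at most $e^b$.

The same norm bound holds for the potentials $-e^t\min(Y,J)$, and hence for $-e^tY$ by monotone convergence. This last kernel dominates those of $U_J$ and $U$. Dominated convergence gives $U_J\to U$ and $U_J^*\to U^*$ strongly. It therefore suffices to prove the inequalities for $V_J$, with data in the domain of $H_0$.

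Weak continuity follows from Nelson's estimate, by testing on bounded continuous cylinder functions compactly supported in $c$.

**Convexity.** We have $\chi'=H\chi$. Put $f=\log\|\chi(t)\|$ and $\omega=f'=\langle\chi,H\chi\rangle/\|\chi\|^2$. By Cauchy–Schwarz,

$$\omega'=2\Big(\frac{\|H\chi\|^2}{\|\chi\|^2}-\omega^2\Big)+\frac{\langle\chi,V_J'\chi\rangle}{\|\chi\|^2}\ge-e^t(\omega+2b).$$

Thus $f+2bt$ is a convex function of $\tau(t)=\int_0^t\exp(-e^u)\,du$. In particular, a nonzero solution never vanishes. Since $t\le\tau\le t+1$ and $|\tau|\ge|t|/e$, convexity gives (5) with $\theta=\tau(t)/\tau(s)$.

**Low energies.** We have

$$(\|\chi\|^2)'\ge\langle\chi,H_0\chi\rangle-2b\|\chi\|^2\ge\tfrac\Lambda2\|\chi\|^2-\Lambda\|E_\Lambda\chi\|^2 .$$

Integrate and let $J\to\infty$ to obtain (6).

**Injectivity.** For a forward solution $\psi'=-H\psi$, the same computation with $V_J'\le4H+2b$ shows that $\log\|\psi(u)\|-bu/2$ is convex in $e^{4u}$. The resulting three-point inequality passes to the limit $J\to\infty$. So $U(t,s)\psi=0$ forces $U(u,s)\psi=0$ for $s<u<t$. Weak continuity gives $\psi=0$. ∎

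**Lemma 3.** For $s<t\le0$ and $q\ge2$,

$$\|U(t,s)f\|_{q,t}\le C_q\|f\|_{2q,s},\qquad \|U(t,s)f\|_{L^q(dc\,d\gamma)}\le C\|f\|_{2q,s}. \tag{7}$$

Here $C$ depends on $q$, $t$ and a lower bound for $t-s$. Likewise,

$$\big\|G\,e^{-\int_s^0V}\big\|_{L^q(M)}\le C\|G\|_{L^{2q}(\mathbb P)} .$$

*Proof.* The first bound follows from Hölder's inequality and Nelson's estimate. For the others, it suffices by Hölder to show that $\exp(Kc_t^2-\int_s^tV)$ has all $\mathbb P$-moments for every $K$. For $0<\eta\le t-s$, Lemma 1 and $n\ge4$ give

$$Kc_t^2-\int_s^tV\le\int_{-\infty}^0e^uY(\xi_u)\,du+2K\max_{t-\eta\le u\le t}(c_u-c_t)^2+C_{K,t,\eta}.$$

The first term has all exponential moments by Jensen's inequality. Since $c_u-c_t$ is a Brownian motion, the second has any prescribed exponential moment once η is small. ∎

In particular, $\chi(t)$ can be integrated against functions that grow polynomially in $c$:

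$$\int|\chi(t)|\,|f|\,dc\,d\gamma\le C\,\|\chi\|\,\|f\|_{4,t},\qquad t\le-1. \tag{8}$$

**Existence of the insertions.** Let $F(u)$ be a smooth family in $\mathcal C_k\cap D(N)$. Dynkin's formula and the product rule give, in integrated form,

$$\partial_u\big[U(t,u)F(u)\big]=U(t,u)(\partial_u+H_0+V)F(u). \tag{9}$$

All random variables involved have all moments.

By (2) and (7), the limit $\psi_p(t)=\lim_{u\to-\infty}U(t,u)F_p(u)$ exists in every norm $\|\cdot\|_{q,t}$ and is independent of $I$. Moreover,

$$\|\psi_p(t)-F_p(t)\|_{q,t}=O(e^{(2I+1-\ell)t}). \tag{10}$$

For a product $X$, choose disjoint discs $D^i\subset D_{e^t}$ of radius ρ around the $x_i$, with boundary fields $\Phi^i$. The Markov property, Hölder's inequality and Nelson's estimate show that the defining limit exists and equals

$$\Psi_X(t)=E\Big[\prod_i\psi_{p_i}(\log\rho)(\Phi^i)\;e^{-S(D_{e^t}\setminus\bigcup_iD^i)}\,\Big|\,\Phi_t\Big]. \tag{11}$$

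If all points lie in $D_{e^s}$, then $\Psi_X(t)=U(t,s)\Psi_X(s)$. So (7) puts $\Psi_X(t)$ in $L^q(dc\,d\gamma)$ for every finite $q\ge2$.

## 4. The oversubtracted hierarchy

For $\Delta\in\frac1n\mathbb N$, let $\Pi_\Delta$ be the orthogonal projection onto the span of the $\psi_p(0)$ with $[p]<\Delta$. The OPE remainder is $(1-\Pi_\Delta)\Psi_X(0)$. We estimate it by pairing it with unit vectors χ such that $\Pi_\Delta\chi=0$.

Fix $0<\delta\le1/(2n)$ and put

$$v=1+n\Delta/\delta,\qquad a_k=\Delta-\delta-k/n .$$

Let $|f|_t$ be the $L^2$ norm for $\mathcal N(0,v+|t|)\otimes\gamma$.

**Lemma 4.** Suppose $\|\chi\|=1$ and $\Pi_\Delta\chi=0$. Then

$$M_k:=\sup_{t\le-1}\ \sup_{0\ne f\in\mathcal C_k}\frac{|\langle\chi(t),f\rangle|}{e^{a_kt}\,|f|_t}$$

is bounded uniformly in χ for every $k$. For $k<n\Delta$,

$$M_k\le(2+\Delta)^{C_\delta(1+\Delta)} .$$

*Proof.* **Starting bound.** By (8), hypercontractivity and comparison of the Gaussian densities,

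$$|\langle\chi(t),f\rangle|\le A_k|f|_t,\qquad A_k=C\,3^{k/2}v^{1/4}.$$

For $k\ge n\Delta$ we have $a_k<0$, so $M_k\le A_k$. We proceed by downward induction. Let $k<n\Delta$, and assume $M_{k'}<\infty$ for all $k'>k$.

**The interaction term.** For $g\in\mathcal C_k$, apply Hölder's inequality with exponents $2(k+2)$ and $2+2/(k+1)$, and then hypercontractivity. This gives

$$|V(u)g|_u\le C(k+2)^{n/2}e^{2u}(v+|u|)^{n/2}|g|_u\le\Gamma e^u|g|_u,\qquad\Gamma=C_\delta(2+\Delta)^n .$$

Since $V(u)g\in\mathcal C_{k+n}$ and $a_{k+n}=a_k-1$,

$$|\langle\chi(u),V(u)g\rangle|\le\Gamma M_{k+n}\,e^{a_ku}\,|g|_u. \tag{12}$$

Fix $t\le-1$ and $f\in\mathcal C_k$. Split $f=f_-+f_+$, where $f_-$ contains the levels $j$ with $j+k/n<\Delta$. The levels of $f_-$ are at most $a_k-\delta$, and those of $f_+$ are at least $a_k+\delta$. Put $f_\pm(u)=e^{-(u-t)H_0}f_\pm$. By (9),

$$\partial_u\langle\chi(u),f_\pm(u)\rangle=\langle\chi(u),V(u)f_\pm(u)\rangle. \tag{13}$$

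**High levels are integrated from $u=-1$.** For $u\ge t$, the heat flow in $c$ is a contraction from $|\cdot|_t$ to $|\cdot|_u$. Hence $|f_+(u)|_u\le e^{-(a_k+\delta)(u-t)}|f|_t$. Integrating (13) over $[t,-1]$ and using (12),

$$|\langle\chi(t),f_+\rangle|\le\big(e^\Delta A_k+\Gamma M_{k+n}/\delta\big)\,e^{a_kt}|f|_t .$$

**Low levels are integrated from $u=-\infty$.** The function $f_-$ lies in a finite-dimensional $H_0$-invariant space, so $f_-(u)$ is also defined for $u<t$. The backward heat flow maps monic Hermite polynomials of variance $v+|t|$ to those of variance $v+|u|$. It therefore increases norms by at most

$$\Big(\frac{v+|u|}{v+|t|}\Big)^{k/2}\le e^{k(t-u)/2v}\le e^{\delta(t-u)/2}.$$

So $|f_-(u)|_u\le e^{(a_k-\delta/2)(t-u)}|f|_t$.

We claim that $\langle\chi(u),f_-(u)\rangle\to0$ as $u\to-\infty$. The level-$j$ component of $f_-(u)$ is the leading term $e^{-ju}g_0(u)$ of some $F_p$, where $p\in\mathcal C_k$ is a combination of monomials of dimension less than Δ. By hypothesis,

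$$\langle\chi(u),F_p(u)\rangle\to\langle\chi,\psi_p(0)\rangle=0 .$$

Each remaining term of $F_p$, with $i\ge1$, contributes at most

$$M_{k+ni}\,e^{(a_k-j+i)u}\,|g_i(u)|_u\to0 .$$

This proves the claim. Integrating (13) over $(-\infty,t]$ now gives

$$|\langle\chi(t),f_-\rangle|\le(2\Gamma M_{k+n}/\delta)\,e^{a_kt}|f|_t .$$

Altogether, $M_k\le e^\Delta A_k+(3\Gamma/\delta)M_{k+n}$. At most $\Delta+1$ iterations reach an index in $[n\Delta,n\Delta+n)$, and the bound follows. ∎

## 5. From short distances to finite distances

**Proposition 5.** There are $C,\kappa>0$ such that, for $\Delta\ge2$ and $-\log\Delta\le t\le0$,

$$\|(1-\Pi_\Delta)\,U(0,t)\|\le C\,e^{\kappa t\Delta/\log\Delta}.$$

*Proof.* Bounded values of Δ are absorbed into $C$, so let Δ be large. By duality, we must bound $\|\chi(t)\|$ for χ as in Lemma 4. Take $\delta=1/(2n)$ and

$$m=\lfloor\Delta\rfloor,\qquad L=C_1\log\Delta,\qquad\Lambda=\eta m/L,\qquad\eta=e^{-6}/72,$$

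with $C_1$ fixed below. For large Δ we have $1\le L\le\Delta/2$ and $\max(1,4b)\le\Lambda\le m$.

We first show that $\chi(u)$ has almost no low-energy part for $u\in[-2L,-L]$. Let α be real with $\alpha^2<2\Lambda$, and let $h\in L^2(\gamma)$ be a unit vector with levels below Λ. The degree of $h$ is then also below Λ. Write

$$e^{i\alpha c}=T+T',\qquad T=\sum_{j<m}\frac{(i\alpha c)^j}{j!},\qquad|T'|\le\frac{|\alpha c|^m}{m!}.$$

*The polynomial part.* We have $Th\in\mathcal C_{2m}$ and $|Th|_u\le\Delta^{C\Delta}$. Since $n\ge4$, we also have $a_{2m}\ge\Delta/4$. Lemma 4 gives

$$|\langle\chi(u),Th\rangle|\le\Delta^{C_2\Delta}e^{-\Delta L/4},$$

where $C_2$ does not depend on $C_1$. Choose $C_1=4C_2+8$. The bound is then at most $e^{-2m}$.

*The Taylor remainder.* Use (8), independence of $c$ and ξ, hypercontractivity, and $m!\ge(m/e)^m$. Since $1+|u|\le3L$,

$$|\langle\chi(u),T'h\rangle|\le C\,3^{\Lambda/2}\Big(\frac{8e^2\Lambda(1+|u|)}m\Big)^{m/2}\le C(72e^2\eta)^{m/2}=Ce^{-2m}.$$

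Plancherel's theorem in $c$ now gives

$$\|E_\Lambda\chi(u)\|^2\le\frac1{2\pi}\int_{\alpha^2<2\Lambda}\sup_h|\langle\chi(u),e^{i\alpha c}h\rangle|^2\,d\alpha\le C\sqrt\Lambda\,e^{-4m}.$$

By (6), for some $\kappa'>0$ and all large Δ,

$$\|\chi(-2L)\|^2\le e^{2b}e^{-\eta m/2}+C\sqrt\Lambda\,e^{-4m}\le e^{-2\kappa'\Delta}.$$

Finally, (5) with $s=-2L$ gives $\|\chi(t)\|\le e^{2b}\exp(-\kappa'\Delta|t|/2eL)$. ∎

### Proof of Theorem 1(a)

If χ is orthogonal to every $\psi_p(0)$, let $\Delta\to\infty$ in Proposition 5. Then $\chi(t)=0$ for every $t<0$, and weak continuity gives $\chi=0$. So the range is dense.

For injectivity, let $p_\ell\ne0$ be the highest-level part of $p$. By (2) and (10),

$$\|e^{\ell t}\psi_p(t)-e^{t\partial_c^2/2}p_\ell\|_{2,t}\to0\qquad(t\to-\infty).$$

The heat flow is a contraction, so $\|e^{t\partial_c^2/2}p_\ell\|_{2,t}\ge\|p_\ell\|_{2,0}>0$. Thus $\psi_p(t)\ne0$ for some $t$. By Lemma 2, $\psi_p(0)=U(0,t)\psi_p(t)\ne0$. ∎

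### Proof of Theorem 1(b)

By (a), the $\psi_B$ form an orthonormal basis, so the expansion is Parseval's identity. By Cauchy–Schwarz, the left side of (3) is at most

$$\|\chi\|\,\|(1-\Pi_\Delta)U(0,\log r)\Psi_X(\log r)\| .$$

Apply Proposition 5. ∎

### Proof of Theorem 1(c)

Let $X_\lambda$ be the rescaled product and put $t=\log\lambda$. In (11), scale the whole configuration of discs by λ. The interaction then occupies a set $\lambda A$, with $A$ fixed, and

$$\|S(\lambda A)\|_{L^q(\mathbb P)}\le C_q\lambda^2|t|^{n/2}.$$

Replace each $\psi_{p_i}$ by $F_{p_i}$ with $I$ large, and replace $e^{-S(\lambda A)}$ by a Taylor polynomial of high order. By (10) and Nelson's estimate, the error in $\|\cdot\|_{4,t}$ is $O(\lambda^K)$ for any prescribed $K$.

Gaussian conditional expectation does not raise degrees. What remains is therefore a finite sum of terms $f\in\mathcal C_k$, for various $k$. Each counterterm step, and each factor of $S$, adds $n$ to the degree and contributes $\lambda^2$ up to logarithms. Hence each term satisfies

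$$|f|_t\le C|t|^C\lambda^{k/n-d}.$$

Lemma 4 and (8) give

$$|\langle\chi(t),\Psi_{X_\lambda}(t)\rangle|\le C|t|^C\lambda^{\Delta-\delta-d},$$

uniformly over unit vectors with $\Pi_\Delta\chi=0$. Since δ is arbitrary,

$$\|(1-\Pi_\Delta)\Psi_{X_\lambda}(0)\|=O(\lambda^{\Delta-d-\varepsilon}).$$

This bounds the tail. Taking $\Delta=[B]$ bounds $C^B_X$. ∎

## 6. Spectators and infinite volume

**Lemma 6.** Let $\chi\in\mathcal H\cap L^4(dc\,d\gamma)$, and let $D'$ and $X'$ be as in Theorem 1(d). Then $X\mapsto\langle XX'\rangle_\chi$ is a state on $D'$.

*Proof.* Let $\Phi'$ be the field on $\partial D'$, and let $\Psi'_X$ be the vector of $X$ on that circle. By the Markov property,

$$\langle XX'\rangle_\chi=E_M\big[\overline{\chi(\Phi_0)}\;G\;\Psi'_X(\Phi')\big].$$

Here $G$ is the product of the factors in (11) belonging to $X'$ and the interaction weight outside $D'$. That interaction region contains an annulus adjacent to the unit circle. So $G\in L^4(M)$ by Lemma 3, and $\bar\chi G\in L^2(M)$. The complex conjugate of its conditional expectation given $\Phi'$ is the required state. ∎

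### Proof of Theorem 1(d)

By (7), $\psi_B\in\mathcal H\cap L^4$. Apply Lemma 6 with $\chi=\psi_B$, and then apply (b) in $D'$. ∎

### Proof of Theorem 1(e)

Let μ and $\mu_T$ be the Gaussian measures with covariance $2\pi(1-\nabla^2)^{-1}$ on the plane and on a square torus $T$ of side $2^j$. Let $S_0$ be the interaction for $P(\varphi)-\varphi^2/4\pi$. The periodic measures are

$$\nu_T=Z_T^{-1}e^{-S_0(T)}\mu_T,$$

and ν is a weak limit point as $j\to\infty$. We use three known inequalities.

1. **Chessboard estimate** [19]. Tile $T$ by $J$ equal squares, an even number along each side. If $F\ge0$ depends on one square and $F_1,\dots,F_J$ are its reflected copies, then $\nu_T(F)\le\nu_T(\prod_iF_i)^{1/J}$.
2. **Linear lower bound** [17, 20]. For $A\subset T$, we have $\|e^{-S_0(A)}\|_{L^q(\mu_T)}\le e^{C_q|T|}$. Also $Z_T\ge e^{-C|T|}$ by Jensen's inequality.
3. **Gaussian Hölder inequality** [21, Theorem 1]. If jointly Gaussian vectors $Z_i$ have covariance at most $r$ times its block diagonal, then $E\prod_if_i(Z_i)\le\prod_i\|f_i\|_r$ for $f_i\ge0$. This extends to fields by finite-dimensional approximation.

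**Step 1: local densities.** Fix a disc $D$ and $r>1$. Centre $D$ in a dyadic square. The covariance and its derivatives decay exponentially. So if the square is large, Schur's test shows that the fields in the reflected copies of $D$ satisfy the hypothesis of the third inequality, uniformly in large $T$.

Let $F\ge0$ depend on the field in $\overline D$. Apply the chessboard estimate to $Fe^{S_0(D)}$, then Hölder's inequality with exponent $r$, then the other two inequalities. The result is

$$\nu_T\big(Fe^{S_0(D)}\big)\le C_r\|F\|_{L^{r^2}(\mu_T)} .$$

By the Markov property, $\nu_T$ restricts on $\overline D$ to $g_Te^{-S_0(D)}\mu_T$, where $g_T$ depends only on the boundary field. By duality, $g_T$ is bounded in each $L^q(\mu_T)$, $q<\infty$, as $T$ grows.

Near $\overline D$, the covariances of $\mu_T$ and μ differ by a kernel tending to zero in $C^\infty$. Their relative density on $\overline D$ is therefore eventually bounded in each $L^q$. It too depends only on the boundary field. Taking weak limits,

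$$\nu|_{\overline D}=g\,e^{-S_0(D)}\mu,\qquad g\in\bigcap_{q<\infty}L^q(\mu),\quad g\text{ a boundary function}. \tag{14}$$

**Step 2: change of reference measure.** Let ρ be the radius of $D$. On the $l$-th Fourier mode, the exterior Dirichlet-to-Neumann operator of $1-\nabla^2$ exceeds the massless one by

$$d_l=\rho K_{l-1}(\rho)/K_l(\rho)>0,\qquad d_l=O(1/l),$$

where the $K_l$ are modified Bessel functions. Comparing the Gaussian quadratic forms gives

$$\mu|_{\overline D}=w\,e^{-\frac1{4\pi}\int_D:\varphi^2:}\,M,\qquad w=\text{const}\cdot\exp\Big(-\frac{d_0c^2}2-\sum_{l\ne0}\frac{d_{|l|}}{4|l|}\xi_l^2\Big).$$

Hence $\nu|_{\overline D}=\chi\,e^{-S(D)}M$ with $\chi=wg$.

For $q=2,4$, the finite measure $w^q\,dc\,d\gamma$ is Gaussian and equivalent to the boundary law under μ. The relative density of two equivalent Gaussian measures lies in $L^{1+\varepsilon}$ for some $\varepsilon>0$ [17, Chapter I]. Hölder's inequality and (14) give $\chi\in L^2\cap L^4$.

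Thus the correlation functions of local operators in ν exist and equal $\langle\,\cdot\,\rangle_\chi$. Choose $D$ to contain $\overline{D_R}$ and all the points of $X'$. Lemma 6 gives the first claim of (e).

If two such measures have the same one-point functions at $0$, then by (a) they have the same χ on every disc centred at $0$. They are therefore equal. ∎

Periodicity was used only to obtain (14). Part (e) holds for every measure with that property.

## 7. Relevant deformations of conformal theories

When $H_0$ has discrete spectrum, the method gives the conformal rate of convergence. In the intended application, $H_0$ is the dilation generator of a unitary conformal theory in $d$ dimensions, and $W$ is the integral over the unit sphere of a scalar field of dimension $d-y$.

**Theorem 2.** Let $H_0\ge0$ have compact resolvent and form domain $\mathcal Q$, and let $y>0$. Let $W$ be a symmetric form on $\mathcal Q$ such that, for every $\varepsilon>0$ and some $b(\varepsilon)\ge0$,

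$$\pm W\le\varepsilon H_0+b(\varepsilon). \tag{15}$$

Let $U$ be the propagator of $\psi'=-H(t)\psi$, where $H(t)=H_0+e^{yt}W$ and $t\le0$. For each member $h$ of an eigenbasis, with $H_0h=E_hh$, there is a solution $\psi_h$ such that $e^{E_ht}\psi_h(t)\to h$ as $t\to-\infty$.

If $\Pi_\Delta$ projects onto the span of the $\psi_h(0)$ with $E_h<\Delta$, then

$$\|(1-\Pi_\Delta)U(0,t)\|\le\exp\Big(\Delta t+\frac2y\inf_{0<\varepsilon\le1/2}\big(\varepsilon\Delta+b(\varepsilon)\big)\Big)=e^{\Delta t+o(\Delta)} .$$

*Proof.* As in (1), put $g_0=h$ and solve

$$(\partial_t+H_0+iy-E_h)g_i=-Wg_{i-1},\qquad i=1,2,\dots,$$

in $\mathcal Q[t]$. A long enough partial sum $F=\sum_ie^{(iy-E_h)t}g_i$ satisfies $(\partial_t+H)F=O(e^{Kt})$ in $\mathcal Q^*$, with $K$ as large as we wish. Lions' existence theorem and the energy estimate provide a correction of size $O(e^{Kt})$ that makes $F$ an exact solution. This gives $\psi_h$.

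Let $\|\chi\|=1$ and $\Pi_\Delta\chi=0$, and define $\chi(t)$ and ω as in Lemma 2. For symmetric forms that are Lipschitz in time with fixed domain, solutions have maximal regularity away from the initial time, and their energy obeys the product rule [22].

Fix $\varepsilon\le\frac12$ and write $b=b(\varepsilon)$. Since $H_0\le2H+2b$, the computation in Lemma 2 gives

$$\omega'\ge-2ye^{yt}(\varepsilon\omega+b).$$

So $(\varepsilon\omega+b)\exp(2\varepsilon e^{yt})$ is nondecreasing, and $\chi(t)$ never vanishes.

For $E_h<\Delta$ we have $\langle\chi(t),\psi_h(t)\rangle=0$, and hence $\langle\chi(t),h\rangle=o(\|\chi(t)\|)$ as $t\to-\infty$. There are finitely many such $h$, so $\liminf_{t\to-\infty}\omega\ge\Delta$. Monotonicity now gives

$$\omega(t)\ge\Delta-2e^{yt}(\varepsilon\Delta+b).$$

Integrate $(\log\|\chi\|)'=\omega$ from $t$ to $0$. ∎

Thus every vector prepared inside radius $r<1$ has a convergent expansion in local operators, with error $r^\Delta e^{o(\Delta)}$.

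Hypothesis (15) must be checked in each model. It holds, at every coupling $z$, for the sine-Gordon interaction $W=z\int{:}\cos\beta(c+\zeta){:}\,d\theta$ with $c\in\mathbb R/(2\pi/\beta)\mathbb Z$ and $\beta^2<1$. Indeed, $|\int{:}e^{i\beta\zeta}{:}\,d\theta|$ has all exponential moments [23], so Gross's inequality applies.

## References

1. K. G. Wilson, Phys. Rev. 179 (1969) 1499.
2. W. Zimmermann, Ann. Phys. 77 (1973) 570.
3. G. Keller, C. Kopper, Commun. Math. Phys. 153 (1993) 245.
4. M. B. Fröb, J. Holland, *All-order existence of and recursion relations for the operator product expansion in Yang-Mills theory*, arXiv:1603.08012.
5. S. Hollands, C. Kopper, Commun. Math. Phys. 313 (2012) 257.
6. J. Holland, S. Hollands, C. Kopper, Commun. Math. Phys. 342 (2016) 385.
7. J. Holland, S. Hollands, J. Math. Phys. 56 (2015) 122303.
8. G. Mack, Commun. Math. Phys. 53 (1977) 155.
9. D. Pappadopulo, S. Rychkov, J. Espin, R. Rattazzi, Phys. Rev. D 86 (2012) 105043.
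10. D. Iagolnitzer, J. Magnen, Commun. Math. Phys. 119 (1988) 609.
11. H. Bostelmann, J. Math. Phys. 46 (2005) 082304.
12. A. Karrila, T. Virtanen, C. Webb, *Operator product expansions of derivative fields in the sine-Gordon model*, arXiv:2503.21326.
13. M. Gubinelli, P. Paulovics, *Composite local observables of sine-Gordon via stochastic analysis*, arXiv:2611.14296.
14. J. Albert, M. Forslund, A. Homrich, *The OPE of lines beyond CFT*, arXiv:2611.33272.
15. S. Agmon, L. Nirenberg, Comm. Pure Appl. Math. 20 (1967) 207.
16. C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, *Conformal bootstrap in Liouville theory*, Acta Math. 233 (2024).
17. B. Simon, *The P(φ)₂ Euclidean (Quantum) Field Theory*, Princeton University Press, 1974.
18. L. Gross, Amer. J. Math. 97 (1975) 1061.
19. J. Fröhlich, B. Simon, Ann. of Math. 105 (1977) 493.
20. F. Guerra, L. Rosen, B. Simon, Ann. Inst. H. Poincaré A 25 (1976) 231.
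21. W.-K. Chen, N. Dafnis, G. Paouris, Adv. Math. 280 (2015) 643; arXiv:1306.2410.
22. W. Arendt, D. Dier, H. Laasri, E. M. Ouhabaz, Adv. Differential Equations 19 (2014) 1043; arXiv:1303.1166.
23. J. Junnila, E. Saksman, C. Webb, Ann. Appl. Probab. 30 (2020) 2099.
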